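\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\p}{\mathbb{P}}
\newcommand{\de}{\,\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\wt}{\widetilde}

\title{Pathwise Uniqueness for Multidimensional Diffusions\\ with Square-Root Degeneracy at the Boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
We prove pathwise uniqueness for multidimensional stochastic differential equations whose coefficients are Lipschitz functions of the state and of the square roots of its distances to the faces of the state space. The process may reach these faces and their intersections, however weak the inward drift. This settles Swart's problem on the unit ball for every value of the drift parameter. It also gives pathwise uniqueness for branching diffusions with interactive rates in the orthant, for multi-allele Wright--Fisher equations with Lipschitz drift, and for the Wishart equation started at a positive definite matrix, in the whole range of drifts for which a solution exists.

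The proof rests on a bound for the local time of the difference of two square-root processes, which is linear in the discrepancy between their coefficients.
\end{abstract}

\section{Introduction}

We study diffusions that can reach the boundary of their state space, and whose dispersion across this boundary vanishes like the square root of the distance to it. The simplest example in dimension $d\ge2$ is the equation
\begin{equation}\label{swart}
\mathrm{d}X(t)=-c\,X(t)\de t+\sqrt{2\big(1-|X(t)|^2\big)}\,\de W(t),\qquad c\ge0,
\end{equation}
in the closed unit ball. \textsc{Swart} \cite{Sw} proved pathwise uniqueness for $c\ge1$ and posed the problem for $0<c<1$. \textsc{DeBlassie} \cite{DB} lowered the threshold to $c>2(\sqrt2-1)$. We shall see that there is no threshold, either for (\ref{swart}) or for the following much larger class of equations.

Fix a Borel set $E\subset\R^d$ and Borel maps $b:E\to\R^d$, $\sigma:E\to\R^{d\times m}$. A \emph{solution} of
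\begin{equation}\label{sde}
\mathrm{d}X(t)=b(X(t))\de t+\sigma(X(t))\de W(t),\qquad 0\le t<\infty,
\end{equation}
is a continuous, adapted, $E$-valued process $X(\cdot)$ that satisfies this equation on a filtered probability space. The filtration obeys the usual conditions, and $W(\cdot)$ is an $m$-dimensional Brownian motion with respect to it. \emph{Pathwise uniqueness} means that two solutions with the same filtration, Brownian motion and initial value are indistinguishable.

Let $U$ be an open ball centered at $z\in E$. Consider $k\ge0$ functions $\rho_1,\dots,\rho_k\in C^2(U)$ with Lipschitz second derivatives, which are nonnegative on $E\cap U$ and vanish at $z$. We think of the sets $\{\rho_i=0\}$ as the \emph{faces} of $E$ through $z$. On $E\cap U$ we set
\begin{align}
\Delta^2(x,y)&:=|x-y|^2+\sum_{i=1}^k\Big(\sqrt{\rho_i(x)}-\sqrt{\rho_i(y)}\Big)^2,\label{Delta}\\
\beta_i&:=b\cdot\nabla\rho_i+\tfrac12\operatorname{tr}\big(\sigma\sigma^{\top}\nabla^2\rho_i\big).\label{beta}
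\end{align}
We call the point $z$ \emph{regular} if $U$, $\rho_1,\dots,\rho_k$ and maps $\gamma_1,\dots,\gamma_k:E\cap U\to\R^m$ can be chosen so that:
\begin{enumerate}
\item[(A)] $b$, $\sigma$ and $\gamma_1,\dots,\gamma_k$ are Lipschitz on $E\cap U$ for the metric $\Delta$;
\item[(B)] $\sigma^\top\nabla\rho_i=\sqrt{\rho_i}\,\gamma_i$ on $E\cap U$, for every $i$;
\item[(C)] for every $i$, either $\gamma_i(z)\neq0$ or $\beta_i(z)>0$.
\end{enumerate}

For $k=0$ this is the local Lipschitz condition. For $k\ge1$, condition (B) says that the ``gap'' $Y_i(\cdot)=\rho_i(X(\cdot))$ between the process and the $i$th face has the square-root dynamics
\begin{equation}\label{gap}
\mathrm{d}Y_i(t)=\beta_i(X(t))\de t+\sqrt{Y_i(t)}\,\gamma_i(X(t))\cdot\mathrm{d}W(t)
\end{equation}
while $X(\cdot)$ stays in $U$. These dynamics need not be autonomous, and the noises of different gaps may be correlated. Condition (C) imposes no relation between the sizes of $\beta_i$ and $\gamma_i$.

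\subsection{Preview}

The main result is Theorem \ref{main}: \emph{if every point of $E$ is regular, then pathwise uniqueness holds for (\ref{sde})}. Condition (C) cannot be omitted; see Remark \ref{necess}. When $E$ is compact and the first alternative in (C) always holds, Theorem \ref{stab} adds that solutions depend on their starting point in a Lipschitz manner, in $L^p$ for some $p>0$.

The argument has three steps. In Section \ref{secLT} we bound the local time of the difference of two processes of the form (\ref{gap}). In Section \ref{secA} we stop two solutions when their distance reaches $\eps$, and show that the integral of $\Delta^2$ along the pair is then of order $\eps^2$, with a small constant. Thus the chance of reaching distance $\eps$ within a short time is at most $1/2$, \emph{whatever the value of $\eps$}. In Section \ref{secS} we observe that two solutions with this property cannot have a first instant of separation.

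Section \ref{secC} treats smooth domains, the orthant and the simplex. Section \ref{secW} treats the Wishart equation and the affine diffusions on the cone of positive semidefinite matrices.

\subsection{Extant Work and Open Questions}

In one dimension, square-root dispersions are covered by the theorem of \textsc{Yamada \& Watanabe} \cite{YW}. Their proof extends to systems in which the dispersion of each coordinate depends on that coordinate alone. For general systems, a H\"older condition of order $1/2$ is not sufficient \cite{WY}. To the best of our knowledge, the state of the subject for the models considered here is as follows.

\smallskip\noindent
$\bullet$ For the ball, the best threshold is that of \textsc{DeBlassie} \cite{DB}. \textsc{Larsson \& Pulido} \cite{LP} extended his method to a class of polynomial diffusions, again under a lower bound on the inward drift. The metric (\ref{Delta}) is due to \textsc{Swart} \cite{Sw}, who showed that it does not increase along two solutions of (\ref{swart}) when $c\ge1$. Subsection \ref{repel} below is in the spirit of his computation.

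\smallskip\noindent
$\bullet$ For branching diffusions with interactive rates, uniqueness \emph{in law} was proved by \textsc{Athreya et al.} \cite{ABBP} and \textsc{Bass \& Perkins} \cite{BP}, and for catalytic networks by \textsc{Dawson \& Perkins} \cite{DP}. These works allow rougher coefficients than ours. Pathwise uniqueness was known only for special systems; see \textsc{He} \cite{He}.

\smallskip\noindent
$\bullet$ For Wright--Fisher diffusions, uniqueness in law goes back to \textsc{Ethier} \cite{Et}. \textsc{Guasoni \& Mayerhofer} \cite{GM} recently proved pathwise uniqueness for equations with one Brownian motion per edge of the simplex, when the boundary is not attained or the drift vanishes. They leave open the case of an arbitrary inward drift.

\smallskip\noindent
$\bullet$ For $n\times n$ Wishart processes, strong solutions were constructed by \textsc{Bru} \cite{Bru} and by \textsc{Mayerhofer, Pfaffel \& Stelzer} \cite{MPS} up to the first visit to the boundary. They are global when the drift parameter is at least $n+1$, whereas weak solutions exist as soon as it is at least $n-1$ \cite{Bru,CFMT}. The results of \textsc{Graczyk \& Ma\l ecki} \cite{GrM} on the eigenvalues concern a different system, with different driving Brownian motions.

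\smallskip
Our argument has a parallel in the proof of pathwise uniqueness given by \textsc{Fernholz, Ichiba \& Karatzas} \cite{FIK} for two colliding particles, which builds on \textsc{Le Gall} \cite{LG}. They isolate the scalar gap that carries all the irregularity. They then compare two copies of this gap through the local times of their linear combinations, and find that the local time of the difference vanishes. We too compare two copies of each gap. Our gaps, however, are coupled with each other and with the remaining coordinates, so we cannot show directly that this local time is zero. What replaces its vanishing is the linear estimate of Proposition \ref{LT}.

Three questions are not settled here. We do not treat Wishart processes started at a matrix of rank $n-2$ or less. We do not treat faces at which $\gamma_i$ and $\beta_i$ vanish together. And since pathwise uniqueness depends on $\sigma$ and not just on $\sigma\sigma^\top$, we make no claim for square roots of the Wright--Fisher covariance that violate (A).

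\section{On the Local Time of a Difference}\label{secLT}

The local time $L^D(\cdot)$ at the origin of a continuous semimartingale $D(\cdot)$ is defined by the \textsc{Tanaka} formula
\begin{equation}\label{tanaka}
|D(t)|=|D(0)|+\int_0^t\operatorname{sgn}(D(s))\de D(s)+2L^D(t);
\end{equation}
see \cite{KS}, section 3.7. Let $\tau$ be a bounded stopping time and $K\ge1$ a constant. Consider two bounded, nonnegative processes that satisfy
\begin{equation}\label{pair}
\mathrm{d}Y=\beta\de t+\sqrt{Y}\,\gamma\cdot\mathrm{d}W,\qquad
\mathrm{d}\wt Y=\wt\beta\de t+\sqrt{\wt Y}\,\wt\gamma\cdot\mathrm{d}W
\end{equation}
on $[0,\tau]$. Here $\beta,\wt\beta,\gamma,\wt\gamma$ are progressively measurable and bounded in norm by $K$. We set
\begin{equation}\label{not}
D:=Y-\wt Y,\qquad r:=\sqrt Y-\sqrt{\wt Y},\qquad
u:=\sqrt Y\gamma-\sqrt{\wt Y}\wt\gamma,\qquad
w:=\sqrt Y\gamma+\sqrt{\wt Y}\wt\gamma .
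\end{equation}
Thus $u$ and $w$ are the dispersions of $Y-\wt Y$ and $Y+\wt Y$, and
\begin{equation}\label{elem}
u=r\,\gamma+\sqrt{\wt Y}\,(\gamma-\wt\gamma),\qquad r^2\le|D|,\qquad (Y+\wt Y)\,r^2\le D^2 .
\end{equation}
If $\gamma\equiv\wt\gamma$, then $\mathrm{d}\langle D\rangle\le K^2|D|\de t$, and $L^D(\cdot)\equiv0$ by the lemma of \textsc{Le Gall} \cite{LG}. The next result says what remains of this when $\gamma$ and $\wt\gamma$ differ.

\begin{prop}\label{LT}
With
\[
\Lambda:=3\,\Big(\E\big[Y(0)+\wt Y(0)+10K^2\tau\big]\cdot\E\int_0^\tau|\gamma-\wt\gamma|^2\de t\Big)^{1/2}
\]
we have
\begin{equation}\label{L1}
\E|D(\tau)|\le\E|D(0)|+\E\int_0^\tau|\beta-\wt\beta|\de t+\Lambda .
\end{equation}
In particular, $\,2\,\E L^D(\tau)\le2\,\E\int_0^\tau|\beta-\wt\beta|\de t+\Lambda$.
\end{prop}

\begin{proof}
Fix $\lambda>0$ and $\eta>0$, and put
\[
S:=Y+\wt Y+\eta,\qquad F:=\sqrt{D^2+\lambda^2S^2}\ \ge\ \lambda\eta .
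\]
The \textsc{It\^o} rule gives
\begin{equation}\label{itoF}
\mathrm{d}F=\frac DF\de D+\frac{\lambda^2S}F\de S+\frac{\lambda^2}{2F^3}\,|S\,u-D\,w|^2\de t .
\end{equation}
We have $|D|\le F$ and $\lambda S\le F$. Hence the first two terms have a bounded dispersion, and their drift is at most $|\beta-\wt\beta|+2K\lambda$.

For the third term, (\ref{elem}) gives $|u|\le K|r|+\sqrt S\,|\gamma-\wt\gamma|$, and clearly $|w|\le2K\sqrt S$. Therefore
\begin{align*}
\frac{\lambda^2}{2F^3}\,|Su-Dw|^2
&\le\frac{3\lambda^2}{2F^3}\Big(K^2S^2r^2+S^3|\gamma-\wt\gamma|^2+4K^2D^2S\Big)\\
&\le\frac32K^2J_\eta+\frac3{2\lambda}\,|\gamma-\wt\gamma|^2+6K^2\lambda,
\end{align*}
where $J_\eta:=\lambda^2S^2r^2/F^3$. Since $r^2\le|D|$, we have $J_\eta\le1$. Where $Y+\wt Y=0$ we have $J_\eta=0$. Elsewhere, the last inequality in (\ref{elem}) gives
\[
\lim_{\eta\downarrow0}J_\eta\le\frac{\lambda^2\,(Y+\wt Y)\,D^2}{\big(D^2+\lambda^2(Y+\wt Y)^2\big)^{3/2}}\le\lambda .
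\]
We take expectations in (\ref{itoF}), use $|D(\tau)|\le F(\tau)$ and $F(0)\le|D(0)|+\lambda S(0)$, and let $\eta\downarrow0$ by bounded convergence. Because $2K+\frac{15}2K^2\le10K^2$, we obtain
\begin{align*}
\E|D(\tau)|\le{}&\E|D(0)|+\E\int_0^\tau|\beta-\wt\beta|\de t\\
&+\lambda\,\E\big[Y(0)+\wt Y(0)+10K^2\tau\big]+\frac3{2\lambda}\,\E\int_0^\tau|\gamma-\wt\gamma|^2\de t .
\end{align*}
The infimum over $\lambda>0$ of the last line is at most $\Lambda$, which proves (\ref{L1}). The second claim follows from (\ref{L1}) and (\ref{tanaka}).
\end{proof}

\begin{rem}
For the probability measure $\mu_\lambda(\mathrm{d}s)=\frac12\lambda^2(\lambda^2+s^2)^{-3/2}\de s$ we have $F=\int_\R|D-sS|\,\mu_\lambda(\mathrm{d}s)$. The last term of (\ref{itoF}) is thus an average of the local times of the linear combinations $D-sS$ of the two processes; compare the proof of pathwise uniqueness in \cite{FIK}. The absolute value is smoothed over a width $\lambda S$ \emph{proportional to the distance from the boundary}, and this is what makes the bound linear.
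\end{rem}

\section{Analysis}\label{secA}

Fix a regular point $z$. The maps in (A) are continuous at $z$, and so are the functions $\beta_i$. Choose $\kappa>0$ smaller than $|\gamma_i(z)|$ for each $i$ with $\gamma_i(z)\ne0$, and smaller than $\beta_i(z)$ for all other $i$. After shrinking $U$, each face is of one of two kinds:
\begin{equation}\label{kinds}
\begin{array}{ll}
\text{\emph{diffusive}:}& |\gamma_i|\ge\kappa\ \text{ on }E\cap U;\\[2pt]
\text{\emph{repelling}:}& \beta_i\ge\kappa\ \text{ and }\ |\gamma_i|^2\le\kappa/30\ \text{ on }E\cap U .
\end{array}
\end{equation}
The $\beta_i$ are sums of products of bounded, $\Delta$-Lipschitz functions, so they too are $\Delta$-Lipschitz. Let $K\ge1$ bound the suprema and the $\Delta$-Lipschitz constants of $b,\sigma,\beta_i,\gamma_i$ on $E\cap U$, as well as the Euclidean Lipschitz constants of the $\rho_i$. In this section $C,C_1,C_2$ denote constants that depend only on $K$, $\kappa$ and $k$.

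Let $\theta\in(0,1)$, to be chosen later. Let $V$ be an open ball centered at $z$, with closure in $U$, on which $\rho_i\le\theta$ for all $i$. Given $\eps>0$, suppose that $X(\cdot)$ and $\wt X(\cdot)$ solve (\ref{sde}) with the same Brownian motion, that their (possibly random) initial values lie in $V$, and that
\begin{equation}\label{start}
\begin{array}{l}
\text{either }\ X(0)=\wt X(0),\\[2pt]
\text{or all faces are diffusive and }\ |X(0)-\wt X(0)|\le\theta\eps .
\end{array}
\end{equation}
We introduce the stopping times
\begin{gather*}
\zeta:=\inf\{t\ge0:X(t)\notin V\text{ or }\wt X(t)\notin V\},\\
\tau_\eps:=\inf\{t\ge0:|X(t)-\wt X(t)|\ge\eps\},\qquad \tau:=\theta\wedge\zeta\wedge\tau_\eps ,
\end{gather*}
and the finite quantity
\begin{equation}\label{A}
A:=\E\int_0^\tau\Delta^2\big(X(t),\wt X(t)\big)\de t .
\end{equation}
Our aim is the bound $A\le C\theta\eps^2$.

Fix a face $i$. By (\ref{gap}), the processes $Y=\rho_i(X)$ and $\wt Y=\rho_i(\wt X)$ satisfy (\ref{pair}) on $[0,\tau]$, with $\beta=\beta_i(X)$, $\gamma=\gamma_i(X)$, $\wt\beta=\beta_i(\wt X)$ and $\wt\gamma=\gamma_i(\wt X)$. We keep the notation (\ref{not}). On $[0,\tau]$ we have $Y,\wt Y\le\theta$ and $|D|\le K\eps$; moreover $|D(0)|\le K\theta\eps$, and
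\begin{equation}\label{coef}
\begin{gathered}
\E\int_0^\tau|\beta-\wt\beta|^2\de t\le K^2A,\qquad \E\int_0^\tau|\gamma-\wt\gamma|^2\de t\le K^2A,\\
\E\int_0^\tau|\beta-\wt\beta|\de t\le K\sqrt{\theta A}.
\end{gathered}
\end{equation}

\subsection{Diffusive Faces}

Proposition \ref{LT} and (\ref{coef}) give
\[
\E|D(\tau)|\le C\big(\theta\eps+\sqrt{\theta A}\,\big).
\]
Since $|D|\le K\eps$, this first-moment bound controls the quadratic variation of $D(\cdot)$. Indeed, the \textsc{It\^o} rule for $D^2$ yields
\begin{align*}
\E\int_0^\tau|u|^2\de t&=\E D^2(\tau)-\E D^2(0)-2\,\E\int_0^\tau D\,(\beta-\wt\beta)\de t\\
&\le K\eps\,\E|D(\tau)|+2K^2\eps\sqrt{\theta A}\ \le\ C\big(\theta\eps^2+\eps\sqrt{\theta A}\,\big).
\end{align*}
The identity in (\ref{elem}), together with $|\gamma|\ge\kappa$ and $\wt Y\le\theta$, shows that $\kappa^2r^2\le2|u|^2+2\theta|\gamma-\wt\gamma|^2$. Hence
\begin{equation}\label{diff}
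\E\int_0^\tau r^2\de t\le C\big(\theta\eps^2+\eps\sqrt{\theta A}+\theta A\big).
\end{equation}

\subsection{Repelling Faces}\label{repel}

If there is a repelling face, then $D(0)=0$ by (\ref{start}). Put $S:=Y+\wt Y+\eta$ as before, and $q_\eta:=D/S\in[-1,1]$. The \textsc{It\^o} rule gives
\[
\mathrm{d}\Big(\frac{D^2}S\Big)=2q_\eta\de D-q_\eta^2\de S+\frac1S\,|u-q_\eta w|^2\de t .
\]
With $g^2:=\kappa/30$ we have $|u|\le g|r|+\sqrt S\,|\gamma-\wt\gamma|$ and $|w|\le2g\sqrt S$. The drift of $D^2/S$ is therefore at most
\[
2q_\eta(\beta-\wt\beta)-2\kappa\,q_\eta^2+3g^2\,\frac{r^2}S+3|\gamma-\wt\gamma|^2+12g^2q_\eta^2 .
\]
All these terms are bounded uniformly in $\eta$. Let $q:=D/(Y+\wt Y)$, with $0/0:=0$. As $\eta\downarrow0$ we have $q_\eta\to q$, and $\lim r^2/S\le q^2$ by (\ref{elem}). The process $D^2/S$ is nonnegative, starts at zero and has bounded dispersion, so bounded convergence leads to
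\[
0\le\E\int_0^\tau\Big(2q\,(\beta-\wt\beta)-\frac{3\kappa}2\,q^2+3|\gamma-\wt\gamma|^2\Big)\de t .
\]
Using $2q(\beta-\wt\beta)\le\frac\kappa2q^2+\frac2\kappa|\beta-\wt\beta|^2$ and (\ref{coef}), we find $\E\int_0^\tau q^2\de t\le CA$. Finally $r^2\le(Y+\wt Y)\,q^2\le2\theta q^2$, so that
\begin{equation}\label{rep}
\E\int_0^\tau r^2\de t\le C\theta A .
\end{equation}

\subsection{Closing the Estimates}

We add (\ref{diff}) and (\ref{rep}) over all faces, and use $|X-\wt X|\le\eps$ on $[0,\tau]$. In view of (\ref{Delta}) and (\ref{A}), this gives
\[
A\le C_1\big(\theta\eps^2+\eps\sqrt{\theta A}+\theta A\big).
\]
Now $C_1\eps\sqrt{\theta A}\le C_1^2\theta\eps^2+A/4$. If $C_1\theta\le1/4$, it follows that
\begin{equation}\label{Abound}
A\le2(C_1+C_1^2)\,\theta\eps^2 .
\end{equation}
We return to the equation (\ref{sde}). Condition (A), the \textsc{It\^o} isometry and (\ref{Abound}) give
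\[
\E\big|X(\tau)-\wt X(\tau)\big|^2\le3\theta^2\eps^2+3K^2(\theta+1)A\le C_2\,\theta\eps^2 .
\]
On the event $\{\tau_\eps\le\theta\wedge\zeta\}$ we have $|X(\tau)-\wt X(\tau)|=\eps$, so this event has probability at most $C_2\theta$. The constants $C_1$ and $C_2$ depend neither on $\theta$ nor on $\eps$. Choosing $\theta$ small, we have proved the following.

\begin{prop}\label{half}
For each regular point $z$ there exist $\theta_z\in(0,1)$ and an open ball $V_z$ centered at $z$ with the following property. For every $\eps>0$, any two solutions driven by the same Brownian motion, started in $V_z$ and obeying (\ref{start}) with $\theta=\theta_z$, satisfy
\[
\p\big(\tau_\eps\le\theta_z\wedge\zeta\big)\le\tfrac12 .
\]
\end{prop}

\section{Synthesis}\label{secS}

We now piece the local estimates together. We shall use the following standard fact. Let $T$ be a stopping time and let $G\subset\{T<\infty\}$ be an event of positive probability, measurable at time $T$. Under $\p(\,\cdot\,|\,G)$, the shifted processes $X(T+\cdot)$ and $\wt X(T+\cdot)$ again solve (\ref{sde}), with the shifted filtration and the Brownian motion $W(T+\cdot)-W(T)$.

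\begin{thm}\label{main}
If every point of $E$ is regular, then pathwise uniqueness holds for the equation (\ref{sde}). Consequently uniqueness in law holds, and every solution with a given starting point is strong.
\end{thm}

\begin{proof}
Let $X(\cdot)$ and $\wt X(\cdot)$ be two solutions with the same Brownian motion and initial value. Set
\[
T:=\inf\{t\ge0:X(t)\neq\wt X(t)\},
\]
and suppose that $\p(T<\infty)>0$. By continuity, $X(T)=\wt X(T)$ on $\{T<\infty\}$. Countably many of the balls $V_z$ cover $E$, so for some $z$ the event $G:=\{T<\infty,\ X(T)\in V_z\}$ has positive probability.

Consider the shifted pair under $\p(\,\cdot\,|\,G)$. Its components start at a common point of the open set $V_z$, so $\zeta>0$ almost surely. By the definition of $T$ they differ at arbitrarily small positive times, so $\tau_\eps\downarrow0$ almost surely as $\eps\downarrow0$. Therefore
\[
\lim_{\eps\downarrow0}\,\p\big(\tau_\eps\le\theta_z\wedge\zeta\,\big|\,G\big)=1,
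\]
which contradicts Proposition \ref{half}. Hence $T=\infty$ almost surely. The last assertion is the theorem of \textsc{Yamada \& Watanabe}; see \cite{YW} or \cite{KS}, section 5.3.D.
\end{proof}

\begin{thm}\label{stab}
Suppose that $E$ is compact, and that each $z\in E$ is regular with $\gamma_i(z)\ne0$ for all $i$. Then there are constants $p>0$ and $C<\infty$ such that any two solutions started at $x$ and $\wt x$, and driven by the same Brownian motion, satisfy
\[
\E\Big[\max_{0\le s\le t}\big|X(s)-\wt X(s)\big|^p\Big]\le C\,e^{Ct}\,|x-\wt x|^p,\qquad 0\le t<\infty .
\]
\end{thm}

\begin{proof}
Write $2R_z$ for the radius of $V_z$. Cover $E$ by finitely many of the open balls $B(z,R_z)$, and let $R$ and $\theta$ be the smallest of the corresponding numbers $R_z$ and $\theta_z$. The coefficients are bounded on $E$. So there is an $h\in(0,\theta]$ such that, conditionally on the past at any stopping time, a solution moves a distance $R/2$ within the next $h$ units of time with probability at most $1/8$.

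Since $E$ is bounded and Theorem \ref{main} applies, we may assume $0<|x-\wt x|\le R/2$. Put $\eps_j:=\theta^{-j}|x-\wt x|$, let $N$ be the largest $j$ with $\eps_j\le R/2$, and let $T_j$ be the first time the two solutions are at distance $\eps_j$.

Fix $j<N$. On $\{T_j<\infty\}$, the point $X(T_j)$ lies in one of the chosen balls $B(z,R_z)$. Given the past at $T_j$, both solutions then stay in $V_z$ during $[T_j,T_j+h]$ with probability at least $3/4$. Proposition \ref{half} applies to the shifted pair with $\eps=\eps_{j+1}$, and shows that $T_{j+1}-T_j>h$ with conditional probability at least $1/4$. With $\varrho:=\frac34+\frac1{4e}<1$ we obtain $\E\,e^{-T_j/h}\le\varrho^j$, and so
\[
\p(T_j\le t)\le e^{t/h}\varrho^j,\qquad 0\le j\le N .
\]
Because $\eps_{N+1}>R/2$, the diameter of $E$ is at most a constant multiple of $\eps_{N+1}$. The expectation in the statement is thus at most
\[
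C\sum_{j=0}^N\eps_{j+1}^p\,\p(T_j\le t)\le C\,e^{t/h}\,\theta^{-p}\,|x-\wt x|^p\sum_{j\ge0}(\varrho\,\theta^{-p})^j .
\]
It remains to choose $p>0$ with $\varrho\,\theta^{-p}<1$.
\end{proof}

\begin{rem}\label{necess}
The equation $\mathrm{d}X=\sqrt X\de t+X\de W$ on $[0,\infty)$ satisfies (A) and (B) at the origin, with $\rho(x)=x$ and $\gamma(x)=\beta(x)=\sqrt x$, but it violates (C). It has two solutions started at the origin, namely $X(\cdot)\equiv0$ and
\[
X(t)=\frac{\Gamma(t)}4\Big(\int_0^t\Gamma(s)^{-1/2}\de s\Big)^2,\qquad \Gamma(t):=e^{W(t)-t/2}.
\]
\end{rem}

\section{Some Special Cases}\label{secC}

The statements in this section assert pathwise uniqueness. Each yields a unique strong solution whenever a weak solution exists, as it does in the models of the works cited.

\subsection{The Ball and Other Smooth Domains}

Let $E=\{\rho\ge0\}$, where $\rho\in C^3(\R^d)$ and $\nabla\rho\neq0$ on $\partial E=\{\rho=0\}$. Let $b$ be locally Lipschitz on $E$.

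\begin{cor}\label{ball}
Suppose that $\sigma=\sqrt\rho\,\Sigma+\Theta$ and $\Theta^\top\nabla\rho=\rho\,v$, where $\Sigma$, $\Theta$ and $v$ are locally Lipschitz on $E$, and that $\Sigma^\top\nabla\rho\ne0$ on $\partial E$. Then pathwise uniqueness holds for (\ref{sde}). In particular, the equation (\ref{swart}) has a pathwise unique, strong solution for every $c\ge0$, every dimension and every starting point in the closed unit ball.
\end{cor}

\begin{proof}
Interior points are regular with $k=0$. At a boundary point take $k=1$, $\rho_1=\rho$ and $\gamma_1=\Sigma^\top\nabla\rho+\sqrt\rho\,v$. Conditions (A)--(C) are then immediate. For (\ref{swart}) we have $\rho=1-|x|^2$, $\Sigma=\sqrt2\,I$ and $\Theta=0$, and weak solutions exist for all $c\ge0$ by \cite{Sw}.
\end{proof}

The next result assumes only properties of the covariance matrix. This matrix fails to be positive semidefinite just outside $E$, so the classical theorem on Lipschitz square roots does not apply to it.

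\begin{cor}\label{root}
Let $\rho$ and the symmetric matrix field $a$ be of class $C^\infty$ on $\R^d$, with $a$ positive definite on $\{\rho>0\}$. Suppose that, on $\partial E$, we have $a\nabla\rho=0$, the rank of $a$ is locally constant, and the inward normal derivative of $a$ is positive definite on $\ker a$. Then pathwise uniqueness holds for (\ref{sde}) with $\sigma=a^{1/2}$, the symmetric square root.
\end{cor}

\begin{proof}
Only a point $z\in\partial E$ needs attention. For $x$ near $z$, let $P(x)$ be the spectral projection of $a(x)$ onto its eigenvalues close to zero; it depends smoothly on $x$. By the rank condition, $P$ projects onto $\ker a$ at nearby points of $\partial E$. Thus $aP$ vanishes there, and $aP=\rho M$ for a smooth symmetric matrix field $M=PMP$.

Differentiating $PaP=\rho M$ at $z$ in the direction $\nu=\nabla\rho(z)$ gives $|\nu|^2M(z)=P\,(\partial_\nu a)\,P$. This matrix is positive definite on the range of $P(z)$. Hence
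\[
\Sigma:=(M+I-P)^{1/2}P\qquad\text{and}\qquad\Theta:=\big(a(I-P)+P\big)^{1/2}(I-P)
\]
are smooth and symmetric near $z$, and $a^{1/2}=\sqrt\rho\,\Sigma+\Theta$ on $E$ near $z$. On $\partial E$ we have $P\nabla\rho=\nabla\rho$. It follows that $\Sigma\nabla\rho\ne0$ and $\Theta\nabla\rho=0$ there, so that $\Theta\nabla\rho=\rho\,v$ with $v$ smooth. The point $z$ is now regular, as in the proof of Corollary \ref{ball}.
\end{proof}

\subsection{Branching Diffusions in the Orthant}

Let $E$ be a Borel subset of $[0,\infty)^d$, and consider the system
\begin{equation}\label{orth}
\mathrm{d}X_i(t)=b_i(X(t))\de t+\sqrt{X_i(t)}\;g_i(X(t))\cdot\mathrm{d}W(t),\qquad i=1,\dots,d .
\end{equation}

\begin{cor}\label{orthant}
Suppose that the $b_i$ and $g_i$ are locally Lipschitz functions of $(\sqrt{x_1},\dots,\sqrt{x_d})$. Suppose also that, at each $x\in E$ with $x_i=0$, either $g_i(x)\neq0$ or $b_i(x)>0$. Then pathwise uniqueness holds for (\ref{orth}).
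\end{cor}

\begin{proof}
At $z\in E$, use the functions $\rho_i(x)=x_i$ for those $i$ with $z_i=0$. For these, $\gamma_i=g_i$ and $\beta_i=b_i$. For the remaining indices, $\sqrt{x_i}$ is a Lipschitz function of $x$ near $z$.
\end{proof}

Let $b$ be locally Lipschitz, and let $f_1,\dots,f_d$ be locally Lipschitz and strictly positive. Corollary \ref{orthant} applies to the super-Markov chains of \cite{ABBP,BP},
\[
\mathrm{d}X_i=b_i(X)\de t+\sqrt{2f_i(X)\,X_i}\,\de W_i ,
\]
with no further assumption. It applies also to the catalytic networks of \cite{DP},
\[
\mathrm{d}X_i=b_i(X)\de t+\Big(2f_i(X)\,X_i\sum_{j\in\mathcal C_i}X_j\Big)^{1/2}\de W_i,\qquad\mathcal C_i\subset\{1,\dots,d\},
\]
provided that $b_i(x)>0$ whenever $x_i=\sum_{j\in\mathcal C_i}x_j=0$. Indeed, $(\sum_{j\in\mathcal C_i}x_j)^{1/2}$ is the Euclidean norm of the vector $(\sqrt{x_j})_{j\in\mathcal C_i}$. Systems in which some types have no catalyst are covered in the same way.

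\subsection{Wright--Fisher Diffusions in the Simplex}

Let $E=\{x\in[0,\infty)^d:\sum_ix_i=1\}$, and fix weights $a_{ij}=a_{ji}\ge0$. Take independent Brownian motions $W_{ij}(\cdot)$ for $i<j$, and set $W_{ji}:=-W_{ij}$. The system
\begin{equation}\label{WF}
\mathrm{d}X_i=b_i(X)\de t+\sum_{j\ne i}\sqrt{a_{ij}X_iX_j}\,\de W_{ij},\qquad i=1,\dots,d,
\end{equation}
is of the form (\ref{orth}), with $|g_i(x)|^2=\sum_{j\neq i}a_{ij}x_j$. We obtain at once the following.

\begin{cor}
Let $b$ be Lipschitz on the simplex. Pathwise uniqueness holds for (\ref{WF}) in each of two cases:
\begin{enumerate}
\item[(i)] all weights $a_{ij}$, $i\ne j$, are positive;
\item[(ii)] the weights are arbitrary, and $b_i>0$ on $\{x_i=0\}$ for every $i$.
\end{enumerate}
In case (i), the estimate of Theorem \ref{stab} holds as well.
\end{cor}

Case (i) contains the classical Wright--Fisher model with arbitrary mutation and selection. The same conclusions hold for its other common form,
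\[
\mathrm{d}X_i=b_i(X)\de t+\sqrt{X_i}\de W_i-X_i\sum_{j}\sqrt{X_j}\de W_j ,
\]
in which $g_i$ equals the $i$th unit vector on the face $\{x_i=0\}$.

\section{The Wishart Equation}\label{secW}

Let $\mathbb S^+$ be the cone of positive semidefinite symmetric $n\times n$ matrices, $n\ge2$. Let $Q$ be an invertible matrix and $W(\cdot)$ an $n\times n$ matrix of independent Brownian motions. We consider $\mathbb S^+$-valued solutions of
\begin{equation}\label{wish}
\mathrm{d}X(t)=B(X(t))\de t+\sqrt{X(t)}\de W(t)\,Q+Q^\top\mathrm{d}W(t)^\top\sqrt{X(t)} .
\end{equation}
The drift $B$ takes symmetric values, is Lipschitz on bounded subsets of $\mathbb S^+$, and satisfies
\begin{equation}\label{inward}
v^\top B(x)\,v\ge(n-1)\,|Qv|^2\qquad\text{whenever }x\in\mathbb S^+\text{ and }xv=0 .
\end{equation}
For affine $B$, this condition follows from the admissibility conditions of \textsc{Cuchiero et al.} \cite{CFMT}, under which weak solutions exist from every starting point (Theorems 2.4 and 2.6 there).

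The matrix square root is a Lipschitz function of $x$ and of the square root of the smallest eigenvalue, as long as the other eigenvalues stay away from zero. So we show first that two eigenvalues never vanish together. The use of elementary symmetric polynomials comes from \textsc{Graczyk, Ma\l ecki \& Mayerhofer} \cite{GMM}, and the logarithmic argument is \textsc{McKean}'s, as in \cite{Bru,MPS}.

\begin{prop}\label{rank}
If a solution of (\ref{wish}) starts at a matrix of rank at least $n-1$, then almost surely it has rank at least $n-1$ at all times.
\end{prop}

\begin{proof}
Put $Z:=(Q^{-1})^\top XQ^{-1}$ and $N:=\sqrt X\,Q^{-1}$. Then $N^\top N=Z$ and
\[
\mathrm{d}Z=\widehat B(Z)\de t+N^\top\mathrm{d}W+\mathrm{d}W^\top N,\qquad\widehat B(y):=(Q^{-1})^\top B(Q^\top yQ)\,Q^{-1}.
\]
By (\ref{inward}), we have $v^\top\widehat B(y)v\ge(n-1)|v|^2$ whenever $yv=0$.

Let $\lambda_1\ge\dots\ge\lambda_n$ be the eigenvalues of $y\in\mathbb S^+$, with orthonormal eigenvectors $v_1,\dots,v_n$. Let $e_k(y)$ be their $k$th elementary symmetric polynomial, with $e_0=1$ and $e_{-1}=0$; it is a polynomial in the entries of $y$. A superscript $(i)$ or $(ij)$ indicates that the corresponding eigenvalues are omitted. We prove by induction on $k=1,\dots,n-1$ that $e_k(Z(\cdot))$ never vanishes. Note that $e_k(Z(0))>0$ for these $k$.

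Fix such a $k$, and a number $M$ so large that $Z(0)$ lies in the region
\[
\mathcal D_M:=\{y\in\mathbb S^+:\operatorname{tr}y<M,\ e_{k-1}(y)>1/M\}.
\]
By the induction hypothesis, the exit time $\zeta_M$ of $Z(\cdot)$ from $\mathcal D_M$ tends to infinity with $M$. The constants $C$ below may depend on $M$.

\smallskip\noindent
$\bullet$ \emph{The drift of $e_k(Z)$.} In the basis $(v_i)$, and for symmetric $h$,
\[
e_k(y+h)=e_k(y)+\sum_ie^{(i)}_{k-1}h_{ii}+\sum_{i<j}e^{(ij)}_{k-2}\big(h_{ii}h_{jj}-h_{ij}^2\big)+O(|h|^3).
\]
In the same basis, at the state $Z=y$, the entries of $\mathrm{d}Z$ on and above the diagonal are uncorrelated. Their variance rates are $4\lambda_i$ for the entry $(i,i)$, and $\lambda_i+\lambda_j$ for the entry $(i,j)$. So the drift of $e_k(Z)$ at $y$ equals
\[
\sum_ie^{(i)}_{k-1}\,v_i^\top\widehat B(y)v_i-\sum_{i<j}(\lambda_i+\lambda_j)\,e^{(ij)}_{k-2}
=\sum_ie^{(i)}_{k-1}\Big(v_i^\top\widehat B(y)v_i-(k-1)\Big).
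\]
Comparing $y$ with $y-\lambda_iv_iv_i^\top$, which annihilates $v_i$, we get $v_i^\top\widehat B(y)v_i\ge n-1-C\lambda_i$. We also have $\sum_ie^{(i)}_{k-1}=(n-k+1)\,e_{k-1}$ and $\sum_i\lambda_ie^{(i)}_{k-1}=k\,e_k$. On $\mathcal D_M$ the drift is therefore at least
\begin{equation}\label{drift}
(n-k)(n-k+1)\,e_{k-1}-Ce_k\ \ge\ 2\,e_{k-1}-Ce_k .
\end{equation}

\noindent
$\bullet$ \emph{The variance rate of $e_k(Z)$.} This rate equals $4\sum_i\lambda_i\big(e^{(i)}_{k-1}\big)^2$. On $\mathcal D_M$ the product $\lambda_1\cdots\lambda_{k-1}$ is bounded away from zero, so $\lambda_k\le Ce_k$.

For $i<k$, every monomial of $e^{(i)}_{k-1}$ contains an index at least $k$. Hence $e^{(i)}_{k-1}\le C\lambda_k\le Ce_k$.

For $i\ge k$ we use $e^{(i)}_{k-1}\le e_{k-1}$. The sum $\sum_{i\ge k}\lambda_ie^{(i)}_{k-1}$ counts each monomial of $e_k$ once for each of its indices that is at least $k$. The monomials counted more than once are at most $C\lambda_k^2$, so this sum is at most $e_k+Ce_k^2$. Altogether, on $\mathcal D_M$,
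\begin{equation}\label{var}
4\sum_i\lambda_i\big(e^{(i)}_{k-1}\big)^2\le4\,e_{k-1}e_k+Ce_k^2 .
\end{equation}

\noindent
$\bullet$ \emph{Conclusion.} By (\ref{drift}) and (\ref{var}), the drift of $\log e_k(Z)$ is at least
\[
\frac{2e_{k-1}}{e_k}-C-\frac{4e_{k-1}e_k+Ce_k^2}{2e_k^2}\ \ge\ -C
\]
as long as $Z$ is in $\mathcal D_M$ and $e_k(Z)>0$. For $0<\eta<1\wedge e_k(Z(0))$, let $T_\eta$ be the first time that $e_k(Z)=\eta$. Optional sampling gives
\[
\E\log e_k\big(Z(t\wedge\zeta_M\wedge T_\eta)\big)\ge\log e_k(Z(0))-Ct .
\]
Since $e_k$ is bounded above on $\mathcal D_M$, the quantity $\log(1/\eta)\,\p(T_\eta\le t\wedge\zeta_M)$ stays bounded as $\eta\downarrow0$. Thus $e_k(Z)$ does not vanish on $[0,t\wedge\zeta_M]$, almost surely. Letting $t$ and $M$ tend to infinity completes the induction. Finally, $e_{n-1}(y)>0$ means exactly that $y$ has rank at least $n-1$.
\end{proof}

\begin{thm}\label{wishart}
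Under (\ref{inward}), pathwise uniqueness holds for the equation (\ref{wish}) from every initial matrix of rank at least $n-1$. In particular, from each such matrix there is a pathwise unique, strong solution for every admissible affine drift, and for the Wishart equation
\[
\mathrm{d}X=\alpha I\de t+\sqrt X\de W+\mathrm{d}W^\top\sqrt X
\]
with any $\alpha\ge n-1$.
\end{thm}

\begin{proof}
By Proposition \ref{rank}, all solutions take values in $E:=\{x\in\mathbb S^+:\operatorname{rank}x\ge n-1\}$. We regard $E$ as a subset of the Euclidean space of symmetric matrices with the trace inner product, and check that all its points are regular. At a positive definite matrix the square root is smooth, and we take $k=0$.

Let $z$ have rank $n-1$. For symmetric $x$ near $z$, the smallest eigenvalue $\rho(x)$ is simple and the others are bounded away from zero. Hence $\rho$ and its eigenprojection $P$ are smooth near $z$, and $\nabla\rho=P$. On $E$ near $z$ we have
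\[
\sqrt x=\sqrt{\rho(x)}\,P(x)+\big(x\,(I-P(x))+P(x)\big)^{1/2}\big(I-P(x)\big),
\]
and the second summand is smooth. So the dispersion $\sigma(x):\omega\mapsto\sqrt x\,\omega\,Q+Q^\top\omega^\top\sqrt x$ is $\Delta$-Lipschitz, with $k=1$ and $\rho_1=\rho$. Moreover $P\sqrt x=\sqrt\rho\,P$, so that
\[
\operatorname{tr}\big(P\,\sigma(x)\omega\big)=2\sqrt{\rho(x)}\,\operatorname{tr}(QP\omega).
\]
This is (B) with $\gamma_1=2PQ^\top$, which is smooth, and is nonzero because $Q$ is invertible. Theorem \ref{main} gives pathwise uniqueness. Strong existence follows from it and from the weak existence results of \cite{CFMT}.
\end{proof}

When the initial matrix is positive definite, the Wishart equation has a solution only for $\alpha\ge n-1$; see \cite{GMM}. For such initial matrices, Theorem \ref{wishart} therefore covers every value of $\alpha$ for which the question of pathwise uniqueness arises.

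\end{document}
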